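\documentclass[12pt,reqno]{amsart}

\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{amsthm}
\usepackage[hmargin=3cm,vmargin=3cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\def\be{{\mathbf e}}
\def\bff{{\mathbf f}}
\def\bh{{\mathbf h}}
\def\bu{{\mathbf u}}
\def\bv{{\mathbf v}}
\def\bw{{\mathbf w}}
\def\bx{{\mathbf x}}
\def\by{{\mathbf y}}
\def\bz{{\mathbf z}}
\def\bzero{{\mathbf 0}}
\def\bxi{{\boldsymbol \xi}}
\def\calE{{\mathcal E}}
\def\calF{{\mathcal F}}
\def\calN{{\mathcal N}}
\def\frJ{{\mathfrak J}}
\def\frm{{\mathfrak m}}
\def\frM{{\mathfrak M}}
\def\C{\mathbb C}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\eps{\varepsilon}
\def\le{\leqslant}
\def\ge{\geqslant}
\def\d{{\,{\rm d}}}
\DeclareMathOperator{\card}{card}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\mes}{mes}

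\begin{document}
\title[Cubic Diophantine inequalities]{Cubic Diophantine inequalities\\ in thirty-one variables}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11D75, 11E76, 11L07, 11P55}
\keywords{Cubic forms, Diophantine inequalities, Davenport--Heilbronn method}
\begin{abstract}
We show that every real cubic form in at least $31$ variables takes arbitrarily small values at non-zero integral points. This improves on the bound $359\,551\,882$ of Freeman. We also obtain the expected asymptotic formula for the distribution of the values of an irrational cubic form whose singular locus has codimension at least $21$. Both conclusions follow from an estimate for the large values of cubic exponential sums, which we prove by comparing three frequencies at a time.
\end{abstract}
\maketitle

\section{Introduction}\label{S1}
A cubic form with integral coefficients has a non-trivial integral zero as soon as it has a modest number of variables. Sixteen suffice by a theorem of Davenport \cite{Dav1963}, and fourteen by one of Heath-Brown \cite{HB2007}, while Bonolis, Browning, Glas and Wang have recently reached the optimal number ten (see the account in \cite[\S1.1]{DW2026}). When the coefficients are real, the natural substitute for a zero is a non-zero integral point at which the form is small. For this problem, the number of variables required has been in the hundreds of millions.\par

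Our purpose in this paper is to bring the real problem into the same range as the integral one. The principal conclusion involves no hypothesis on either the singularities of the form or the Diophantine nature of its coefficients.

\begin{theorem}\label{T1.1}
There is an absolute constant $\delta>0$ with the following property. Suppose that $n\ge 31$, and let $C\in \R[x_1,\ldots ,x_n]$ be a cubic form. Then, whenever $P$ is sufficiently large in terms of $C$, there exists $\bx\in \Z^n$ with
\[
0<|\bx|\le P\quad \text{and}\quad |C(\bx)|<P^{-\delta}.
\]
\end{theorem}

Denote by $n_0$ the least integer such that the inequality $|C(\bx)|<1$ has a non-zero integral solution for every real cubic form $C$ in $n_0$ variables. The existence of $n_0$ was established by Pitman \cite{Pit1968}, who showed that $n_0\le 1314^{256}$, and Schmidt \cite{Sch1980} later treated forms of every odd degree. The best bound known to us is $n_0\le 359\,551\,882$, due to Freeman \cite{Fre2000}. Fewer variables are needed for forms of special shape, such as the diagonal forms considered by Baker, Br\"udern and Wooley \cite{BBW1995} and the split forms considered by Chow \cite{Cho2014}. In the opposite direction, Mordell \cite{Mor1937} constructed integral cubic forms in nine variables having no non-trivial integral zero. Thus we now have
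\[
10\le n_0\le 31.
\]
One expects that $n_0=10$, and this our methods do not reach.\par

In order to describe the estimate behind Theorem~\ref{T1.1}, we need an invariant of the form $C$. Let $T$ be the symmetric trilinear form with $T(\bx,\bx,\bx)=6C(\bx)$. We define $\nu=\nu(C)$ to be the least value of $\codim V+\codim W$, as $V$ and $W$ run over the pairs of linear subspaces of $\R^n$ for which
\begin{equation}\label{1.1}
T(\bv,\bw,\bw')=0\qquad (\bv\in V,\ \bw,\bw'\in W).
\end{equation}
Then $0\le \nu\le n$, and $\nu=0$ only when $C$ vanishes identically. Next, fix a smooth, compactly supported function $w:\R^n\to [0,\infty)$ with $w(\bzero)>0$, and put
\begin{equation}\label{1.2}
S(\alpha)=P^{-n}\sum_{\bx\in \Z^n}w(\bx/P)e(\alpha C(\bx)).
\end{equation}

\begin{theorem}\label{T1.2}
Let $C$ be a real cubic form, and suppose that $0<\kappa<\nu(C)$. Then, uniformly for $P\ge 1$, $L\ge 1$ and $s>0$, one has
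\[
\mes\{ \alpha\in [-L,L]:|S(\alpha)|\ge s\}\ll LP^{-3}s^{-20/\kappa}.
\]
\end{theorem}

When $\nu\ge 21$, this estimate is strong enough to determine the distribution of the values of $C$. We call $C$ \emph{irrational} when it is not a real multiple of a form with integral coefficients, and we write $\calN(P;a,b)$ for the number of $\bx\in \Z^n$ with $|\bx|\le P$ and $a<C(\bx)<b$.

\begin{theorem}\label{T1.3}
Let $C$ be an irrational cubic form with $\nu(C)\ge 21$. Then the limit
\begin{equation}\label{1.3}
\frJ=\lim_{\eta\to 0+}(2\eta)^{-1}\mes\{\bx\in [-1,1]^n:|C(\bx)|<\eta\}
\end{equation}
exists and is positive, and for any fixed real numbers $a<b$ one has
\[
\calN(P;a,b)=(\frJ+o(1))(b-a)P^{n-3}.
\]
\end{theorem}

Write $\sigma$ for the dimension of the affine variety $\{\bx\in \C^n:\nabla C(\bx)=\bzero\}$. We show in Lemma~\ref{L2.1} that $\nu\ge n-\sigma$, and so we obtain a cubic analogue of Oppenheim's conjecture.

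\begin{corollary}\label{C1.4}
Let $C$ be an irrational cubic form with $n-\sigma\ge 21$. Then the conclusion of Theorem~\ref{T1.3} holds, and in particular $C(\Z^n)$ is dense in $\R$.
\end{corollary}

The arguments of Pitman and Freeman pass to a sublattice on which the form is almost diagonal, and this step is very costly. We instead apply the Davenport--Heilbronn method to the form itself. When $\nu\le 20$ and $n\ge 31$, Minkowski's theorem already produces small values. When $\nu\ge 21$, the difficulty is that rational approximations to $\alpha$ say nothing about $S(\alpha)$. A way around it was found for quadratic forms by Bentkus and G\"otze \cite{BG1999}, who showed that the exponential sum cannot be large at two frequencies whose difference is small but not too small. This principle was developed by M\"uller \cite{Mul2008}, and extended to forms of higher degree by Rydin Myerson \cite{RM2018}. The geometric input that it requires in the cubic case was supplied in \cite{RM2019}, by an adaptation to real forms of an argument of Davenport \cite{Dav1963}. Our Lemma~\ref{L2.3} is a variant of that input, for which we give a short proof. Rydin Myerson's methods lead to a version of Theorem~\ref{T1.2} with $24$ in place of $20$. They thus require $25$ variables for non-singular forms, and in combination with our Lemma~\ref{L2.2} they would give $n_0\le 37$.\par

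The further saving has two sources. We use short van der Corput shifts, as in \cite{HB2007}, to enlarge the range of differences in which two frequencies repel one another. This does not help with the values of $|S(\alpha)|$ below $P^{-\nu/8}$, which lie beyond the reach of the estimate for pairs, and to handle these we compare three frequencies. The motivation comes from linear algebra. If $B$ is a non-singular $n\times n$ matrix, then the ranks of two distinct members of a pencil $A+tB$ add up to at least $n$, whereas the ranks of three add up to at least $2n$. In Lemma~\ref{L4.2} we establish a counterpart of the latter fact modulo $1$, valid when the differences between the three frequencies are in a rational ratio of small height. A packing argument then locates such triples in every set of sufficiently large measure.\par

\noindent\textbf{Notation.} We write $e(z)=e^{2\pi iz}$. When $\bx\in\R^n$, we put $|\bx|=\max_i|x_i|$ and $\|\bx\|=\min_{\by\in\Z^n}|\bx-\by|$, and we denote Lebesgue measure by $\mes$. Sums over vectors run over integral vectors. Unless we indicate otherwise, implicit constants may depend on $C$, $w$ and $\kappa$, and on the function $\psi$ introduced in \S\ref{S5}. They never depend on $P$, $L$, $s$ or the frequencies under consideration. The symbol $o(1)$ refers to the limit $P\to\infty$.

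\section{Geometric preliminaries}\label{S2}
In this section we extract the information that we need from the invariant $\nu$. We begin by comparing it with the dimension of the singular locus.

\begin{lemma}\label{L2.1}
One has $\nu\ge n-\sigma$.
\end{lemma}

\begin{proof}
Suppose that $V$ and $W$ satisfy \eqref{1.1}. When $\bw\in W\otimes\C$, the linear form $\bv\mapsto \bv\cdot\nabla C(\bw)=\tfrac12T(\bv,\bw,\bw)$ vanishes on $V$. Within $W\otimes\C$, the condition $\nabla C(\bw)=\bzero$ therefore amounts to $\codim V$ homogeneous equations, whence $\sigma\ge \dim W-\codim V$.
\end{proof}

The next lemma disposes of the forms for which $\nu$ is small.

\begin{lemma}\label{L2.2}
Suppose that $\nu\ge 1$. Then for all large $P$ there exists $\bx\in\Z^n$ with $0<|\bx|\le P$ and $C(\bx)\ll P^{3-2n/\nu}$.
\end{lemma}

\begin{proof}
Take $V$ and $W$ satisfying \eqref{1.1} with $\codim V+\codim W=\nu$. There is a basis $\bff_1,\ldots,\bff_n$ of $\R^n$, of determinant $1$, that contains both a basis of $V$ and a basis of $W$. Let $m_i\in\{0,1,2\}$ count how many of the two spaces fail to contain $\bff_i$, so that $m_1+\ldots+m_n=\nu$. If $m_i+m_j+m_k\le 1$, then two of the vectors $\bff_i,\bff_j,\bff_k$ lie in $V\cap W$, and the third lies in $V$ or in $W$. In either case \eqref{1.1} shows that $T(\bff_i,\bff_j,\bff_k)=0$.\par

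Let $X\ge1$. By Minkowski's theorem, there is a non-zero integral vector $\bx=\xi_1\bff_1+\ldots+\xi_n\bff_n$ with $|\xi_i|\le X^{1-nm_i/\nu}$ for $1\le i\le n$. Then $|\bx|\ll X$, and
\[
C(\bx)\ll \sum_{m_i+m_j+m_k\ge 2}|\xi_i\xi_j\xi_k|\ll X^{3-2n/\nu}.
\]
The lemma follows on taking $X$ to be a small constant multiple of $P$.
\end{proof}

From now on we fix a number $\kappa$ with $0<\kappa<\nu$. Let $M(\bh)$ be the Hessian matrix of $C$ at $\bh$, so that
\begin{equation}\label{2.1}
\bz\cdot M(\bh)\by=T(\bh,\by,\bz)\quad\text{and}\quad M(\bh)\by=M(\by)\bh.
\end{equation}
Denote the absolute values of its eigenvalues by $\lambda_1(\bh)\ge\ldots\ge\lambda_n(\bh)$, and put
\[
\Psi_U(\bh)=\prod_{j=1}^n(1+U\lambda_j(\bh))^{-1}.
\]

\begin{lemma}\label{L2.3}
Whenever $1\le U\le X$, one has
\[
X^{-n}\sum_{|\bh|\le X}\Psi_U(\bh/X)\ll U^{-\kappa}.
\]
\end{lemma}

\begin{proof}
We may suppose that $U\ge2$. The functions $\lambda_j$ are Lipschitz continuous, so $\Psi_U$ varies by at most a bounded factor on any cube of side $2/X$. It therefore suffices to show that
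\begin{equation}\label{2.2}
\int_{[-1,1]^n}\Psi_U(\bh)\d\bh\ll U^{-\nu}(\log U)^n.
\end{equation}

Let $g_1,\ldots,g_r$ be the list of polynomials consisting of $h_1,\ldots,h_n$ together with all those minors of $M(\bh)$ that do not vanish identically. Let $\Omega$ be the set of $\bh\in[-1,1]^n$ with $|g_l(\bh)|\ge U^{-n^2}$ for every $l$. A non-zero form of degree $d\ge1$ is smaller than $\eta$ in absolute value on a subset of $[-1,1]^n$ of measure $O(\eta^{1/d})$, as one sees by factorising it on the lines parallel to a vector at which it does not vanish. Since $\deg g_l\le n$, the complement of $\Omega$ contributes $O(U^{-n})$ to the integral in \eqref{2.2}.\par

Fix $\bh\in\Omega$, and abbreviate $\lambda_j(\bh)$ to $\lambda_j$. From the vectors $\nabla g_l(\bh)/g_l(\bh)$, select $n$ whose determinant has the largest absolute value, and call this value $D(\bh)$. It is positive, since the coordinate functions occur in our list. Let $A$ be the inverse of the matrix having the selected vectors as its rows. By Cramer's rule, every vector $\nabla g_l(\bh)/g_l(\bh)$ is a linear combination of these rows with coefficients in $[-1,1]$. Hence
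\begin{equation}\label{2.3}
|A\bu\cdot\nabla g_l(\bh)|\le n|\bu||g_l(\bh)|\qquad(\bu\in\R^n,\ 1\le l\le r).
\end{equation}
On applying this bound to the coordinate functions, we find that the singular values $a_1\ge\ldots\ge a_n>0$ of $A$ are all $O(1)$. Their product is $D(\bh)^{-1}$.\par

Let $\by_1,\ldots,\by_n$ be an orthonormal basis with $M(\bh)\by_j=\pm\lambda_j\by_j$. We show by induction that for $1\le j\le\nu$ one has
\begin{equation}\label{2.4}
T(A\bu,\by_k,\by_l)\ll|\bu|\lambda_j\quad(k,l\ge j)\qquad\text{and}\qquad a_{n-\nu+j}\ll\lambda_j.
\end{equation}
Suppose that these bounds hold for all indices smaller than $j$. In particular, the numbers $\lambda_1,\ldots,\lambda_{j-1}$ are positive. Given $k,l\ge j$, let $g(\bx)$ be the minor of the matrix $(T(\bx,\by_p,\by_q))_{p,q}$ with rows $1,\ldots,j-1,k$ and columns $1,\ldots,j-1,l$. By the Cauchy--Binet formula, this is a linear combination of the $j\times j$ minors of $M(\bx)$ with bounded coefficients. Each of the latter is $O(\lambda_1\cdots\lambda_j)$ at $\bx=\bh$, and so \eqref{2.3} gives
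\[
A\bu\cdot\nabla g(\bh)\ll|\bu|\lambda_1\cdots\lambda_j.
\]
On the other hand, at $\bx=\bh$ the submatrix defining $g$ is diagonal, with entries $\pm\lambda_1,\ldots,\pm\lambda_{j-1}$ and a final entry of absolute value at most $\lambda_j$. Differentiating its determinant, we see that
\[
A\bu\cdot\nabla g(\bh)=\pm\lambda_1\cdots\lambda_{j-1}T(A\bu,\by_k,\by_l)+O\biggl(\lambda_1\cdots\lambda_j\sum_{i<j}\frac{|T(A\bu,\by_i,\by_i)|}{\lambda_i}\biggr).
\]
The first bound in \eqref{2.4} now follows from the inductive hypothesis.\par

To obtain the second, let $V$ be spanned by left singular vectors of $A$ belonging to $a_1,\ldots,a_{n-\nu+j}$, and let $W$ be spanned by $\by_j,\ldots,\by_n$. Every unit vector in $V$ has the shape $A\bu$ with $|\bu|\le 1/a_{n-\nu+j}$. Thus, for unit vectors $\bv\in V$ and $\bw,\bw'\in W$, we have
\[
T(\bv,\bw,\bw')\ll\lambda_j/a_{n-\nu+j}.
\]
But $\codim V+\codim W=\nu-1$, so no pair of subspaces of these dimensions satisfies \eqref{1.1}. By the compactness of the Grassmannians, the maximum of $|T(\bv,\bw,\bw')|$ over such unit vectors exceeds a positive number depending only on $C$. This completes the induction.\par

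It follows from \eqref{2.4} that
\[
\Psi_U(\bh)\le U^{-\nu}(\lambda_1\cdots\lambda_\nu)^{-1}\ll U^{-\nu}(a_1\cdots a_n)^{-1}=U^{-\nu}D(\bh).
\]
Now $D(\bh)$ is at most the sum of the absolute values of the Jacobians of the finitely many maps
\[
\bh\mapsto(\log|g_{l_1}(\bh)|,\ldots,\log|g_{l_n}(\bh)|).
\]
Each such map sends $\Omega$ into a cube of side $O(\log U)$. Moreover, by B\'ezout's theorem, each point has at most $(2n)^n$ preimages at which the Jacobian is non-zero. The change of variables formula therefore shows that $\int_\Omega D(\bh)\d\bh\ll(\log U)^n$, and \eqref{2.2} follows.
\end{proof}

\section{An auxiliary counting problem}\label{S3}
Differencing reduces the estimation of $S(\alpha)$ to that of the number of solutions of certain linear inequalities modulo $1$. When $A$ is a real $n\times n$ matrix and $Y,Z\ge1$, we put
\[
\rho(A;Y,Z)=Y^{-n}\card\{\by\in\Z^n:|\by|\le Y,\ \|A\by\|\le1/Z\}.
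\]
Consider the integral vectors $\by$ in a given cube of side $Y$ for which $A\by$ lies, modulo $\Z^n$, in a given cube of side $1/Z$. By subtracting one of them from all the others, we see that there are at most $Y^n\rho(A;Y,Z)$ such vectors. A subdivision into cubes then shows that for any fixed $K\ge1$, and uniformly for $\bxi\in\R^n$ and $1\le Y_0\le Y$, one has
\begin{equation}\label{3.1}
\card\{\by\in\Z^n:|\by|\le KY,\ \|A\by+\bxi\|\le K/Z\}\ll_K Y^n\rho(A;Y_0,Z).
\end{equation}
In particular, we have $\rho(A;Y,Z)\ll\rho(A;Y_0,Z)$.

\begin{lemma}\label{L3.1}
Suppose that $\bh\in[-1,1]^n$, that $\theta>0$, and that
\[
1\le U\le\min\{Y,Z,\theta^{-1},\theta YZ\}.
\]
Then $\rho(\theta M(\bh);Y,Z)\ll\Psi_U(\bh)$.
\end{lemma}

\begin{proof}
Put $Y_0=\min\{Y,\theta^{-1}\}$, so that $Y_0\ge U$ and $\theta Y_0Z\ge U$. By \eqref{3.1}, it suffices to estimate $\rho(\theta M(\bh);Y_0,Z)$. When $|\by|\le Y_0$, one has $|\theta M(\bh)\by|\ll1$, and hence there are $O(1)$ possibilities for the integral vector nearest to $\theta M(\bh)\by$. Once this vector is fixed, the point $\by$ is confined to a rectangular box whose axes are eigenvectors of $M(\bh)$. The $j$-th side of this box has length
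\[
\ll\frac{Y_0}{1+\theta Y_0Z\lambda_j(\bh)}\le\frac{Y_0}{1+U\lambda_j(\bh)}.
\]
The last quantity is $\gg1$, since $Y_0\ge U\ge 1$ and $\lambda_j(\bh)\ll1$. The box therefore contains $O(Y_0^n\Psi_U(\bh))$ integral points.
\end{proof}

Next we average over $\bh$. When $\gamma>0$ and $X,Y,Z\ge1$, write
\[
\Phi(\gamma;X,Y,Z)=X^{-n}\sum_{|\bh|\le X}\rho(\gamma M(\bh);Y,Z).
\]

\begin{lemma}\label{L3.2}
Suppose that $1\le U\le\min\{X,Y,Z,\gamma^{-1/2},\gamma XYZ\}$. Then
\[
\Phi(\gamma;X,Y,Z)\ll U^{-\kappa}.
\]
\end{lemma}

\begin{proof}
Put $X_0=\min\{X,(\gamma U)^{-1}\}$, so that $U\le X_0\le X$. The quantity $(XY)^n\Phi(\gamma;X,Y,Z)$ counts pairs $(\bh,\by)$, and in view of \eqref{2.1} we may apply \eqref{3.1} to the variable $\bh$ for each fixed $\by$. This shows that
\[
\Phi(\gamma;X,Y,Z)\ll\Phi(\gamma;X_0,Y,Z).
\]
With $\theta=\gamma X_0$, we have $\theta^{-1}\ge U$ and $\theta YZ=\min\{\gamma XYZ,YZ/U\}\ge U$. Hence Lemma~\ref{L3.1} yields $\rho(\gamma M(\bh);Y,Z)\ll\Psi_U(\bh/X_0)$ for $|\bh|\le X_0$, and the conclusion follows from Lemma~\ref{L2.3}.
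\end{proof}

We now relate these counting functions to the sum \eqref{1.2}. It is essential that the same shift $\bh$ be used at every frequency.

\begin{lemma}\label{L3.3}
Let $m\in\{2,3\}$ and $1\le X\le P$. Then for all real numbers $\alpha_1,\ldots,\alpha_m$ one has
\[
\prod_{i=1}^m|S(\alpha_i)|^2\ll X^{-n}\sum_{|\bh|\le X}\prod_{i=1}^m\rho(\alpha_iM(\bh);P,P)^{1/2}.
\]
\end{lemma}

\begin{proof}
Write $f_\alpha(\bx)=w(\bx/P)e(\alpha C(\bx))$ and
\[
S_\bh(\alpha)=P^{-n}\sum_{\bx}f_\alpha(\bx+\bh)\overline{f_\alpha(\bx)}.
\]
By translating all variables by a common vector $\bu$ and averaging, we obtain
\[
\prod_{i=1}^mS(\alpha_i)=P^{-mn}\lfloor X\rfloor^{-n}\sum_{\bx_1,\ldots,\bx_m}\ \sum_{\bu\in[1,X]^n}\ \prod_{i=1}^mf_{\alpha_i}(\bx_i+\bu).
\]
Only $O(P^{mn})$ tuples $(\bx_1,\ldots,\bx_m)$ contribute, and so Cauchy's inequality gives
\begin{equation}\label{3.2}
\prod_{i=1}^m|S(\alpha_i)|^2\ll X^{-n}\sum_{|\bh|\le X}\prod_{i=1}^m|S_\bh(\alpha_i)|.
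\end{equation}

The second difference of $C(\bx)$ with steps $\bh$ and $\by$ is equal to $T(\bh,\by,\bx)$ plus a term independent of $\bx$. Consequently,
\[
|S_\bh(\alpha)|^2\le P^{-2n}\sum_{|\by|\ll P}\Bigl|\sum_\bx w_{\bh,\by}(\bx/P)e(\alpha\bx\cdot M(\bh)\by)\Bigr|,
\]
where $w_{\bh,\by}$ is a product of four translates of $w$. By Poisson summation, the inner sum is $O(P^n(1+P\|\alpha M(\bh)\by\|)^{-n-1})$. We cover $[-\frac12,\frac12]^n$ by a grid of cubes of side $1/P$, sort the vectors $\by$ according to the cube containing $\alpha M(\bh)\by$ modulo $\Z^n$, and apply \eqref{3.1}. In this way we find that
\[
|S_\bh(\alpha)|^2\ll\rho(\alpha M(\bh);P,P)\sum_{\bz\in\Z^n}(1+|\bz|)^{-n-1}\ll\rho(\alpha M(\bh);P,P).
\]
The lemma follows on substituting this bound into \eqref{3.2}.
\end{proof}

\section{The distribution of large values}\label{S4}
We are now in a position to prove Theorem~\ref{T1.2}. The first step is a form of the repulsion principle of \cite{RM2018}, with a longer range for the difference $\beta$.

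\begin{lemma}\label{L4.1}
Suppose that $1\le U\le P$ and $UP^{-3}\le\beta\le U^{-3/2}$. Then for every real number $\alpha$ one has
\[
S(\alpha)S(\alpha+\beta)\ll U^{-\kappa/4}.
\]
\end{lemma}

\begin{proof}
Write $M=M(\bh)$, and consider the pairs of integral vectors $\by_0,\by_1$ with
\[
|\by_0|,|\by_1|\le P,\quad\|\alpha M\by_0\|\le1/P\quad\text{and}\quad\|(\alpha+\beta)M\by_1\|\le1/P.
\]
There are $O(P^n)$ possible values for $\bu=\by_0+\by_1$, and one has $\|\beta M\by_1+\alpha M\bu\|\le2/P$. It therefore follows from \eqref{3.1} that
\begin{equation}\label{4.1}
\rho(\alpha M;P,P)\rho((\alpha+\beta)M;P,P)\ll\rho(\beta M;P,P).
\end{equation}

Put $X=\min\{P,(\beta U)^{-1}\}$ and $\theta=\beta X$. Our hypotheses ensure that $X\ge U^{1/2}$, that $\theta^{-1}\ge U$, and that $\theta P^2=\min\{\beta P^3,P^2/U\}\ge U$. Also, when $0\le\lambda\ll1$, one has $(1+U^{1/2}\lambda)^2\ll1+U\lambda$. Thus Lemma~\ref{L3.1} shows that for $|\bh|\le X$ we have
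\[
\rho(\beta M(\bh);P,P)^{1/2}\ll\Psi_U(\bh/X)^{1/2}\ll\Psi_{\sqrt U}(\bh/X).
\]
On combining this bound with \eqref{4.1} and Lemmata \ref{L3.3} and \ref{L2.3}, we conclude that $|S(\alpha)S(\alpha+\beta)|^2\ll U^{-\kappa/2}$.
\end{proof}

At its strongest, Lemma~\ref{L4.1} bounds the smaller of two sums by $O(P^{-\kappa/8})$. With three frequencies one can reach $O(P^{-\kappa/6})$.

\begin{lemma}\label{L4.2}
Let $Q\le P$, and suppose that $\beta_1$ and $\beta_2$ are real numbers with
\begin{equation}\label{4.2}
P^{-2}\le\beta_1<\beta_2\le\beta_1+P^{-2}.\end{equation}
Assume that $\beta_1/\beta_2$ is a rational number with denominator at most $Q$. Then for every real number $\alpha$ one has
\[
S(\alpha)S(\alpha+\beta_1)S(\alpha+\beta_2)\ll(P^2/Q)^{-\kappa/4}.
\]
\end{lemma}

\begin{proof}
Write $\beta_1=a\tau$ and $\beta_2=b\tau$, where $a$ and $b$ are coprime integers with $0<a<b\le Q$, and put $\gamma=ab(b-a)\tau$. With $M=M(\bh)$, we count the triples of integral vectors $\by_0,\by_1,\by_2\in[-P,P]^n$ for which each of the vectors
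\begin{equation}\label{4.3}
\alpha M\by_0,\qquad(\alpha+a\tau)M\by_1,\qquad(\alpha+b\tau)M\by_2
\end{equation}
lies within $1/P$ of $\Z^n$. Set
\[
\bu=\by_0+\by_1+\by_2\quad\text{and}\quad\bv=a\by_1+b\by_2.
\]
There are $O(P^n)$ choices for $\bu$. Next, we have $|\bv|\le2bP$, and by adding the three vectors \eqref{4.3} we find that
\[
\|\tau M\bv+\alpha M\bu\|\le3/P.
\]
For each $\bu$, therefore, the bound \eqref{3.1} leaves $O((bP)^n\rho(\tau M;bP,P))$ choices for $\bv$.\par

Now fix $\bu$ and $\bv$, together with one triple $(\by_0^*,\by_1^*,\by_2^*)$ giving rise to them. Since $(a,b)=1$, any other such triple satisfies $\by_1=\by_1^*-b\bz$ and $\by_2=\by_2^*+a\bz$ for some $\bz\in\Z^n$ with $|\bz|\le2P/b$, and it is determined by $\bz$. We add $a$ times the second of the vectors \eqref{4.3} to $b$ times the third, and obtain
\[
\|\gamma M\bz+\alpha M\bv+\tau M(a^2\by_1^*+b^2\by_2^*)\|\le2b/P.
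\]
A further application of \eqref{3.1} shows that there are $O((P/b)^n\rho(\gamma M;P/b,P/b))$ choices for $\bz$. On multiplying the three estimates and dividing by $P^{3n}$, we arrive at the bound
\begin{multline*}
\rho(\alpha M;P,P)\rho((\alpha+\beta_1)M;P,P)\rho((\alpha+\beta_2)M;P,P)\\
\ll\rho(\tau M;bP,P)\rho(\gamma M;P/b,P/b).
\end{multline*}
By Lemma~\ref{L3.3} with $X=P$, followed by Cauchy's inequality, we infer that
\begin{equation}\label{4.4}
|S(\alpha)S(\alpha+\beta_1)S(\alpha+\beta_2)|^4\ll\Phi(\tau;P,bP,P)\Phi(\gamma;P,P/b,P/b).
\end{equation}

The hypothesis \eqref{4.2} states that $(b-a)\tau\le P^{-2}\le a\tau$. Hence
\[
\tau\le P^{-2}\le b\tau\quad\text{and}\quad bP^{-2}\le\gamma\le b^2P^{-2}.
\]
We may therefore apply Lemma~\ref{L3.2} with $U=P$ to the first factor on the right hand side of \eqref{4.4}, and with $U=P/b$ to the second. Their product is thus $O((P^2/b)^{-\kappa})$, and this proves the lemma.
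\end{proof}

It remains to find triples of this kind in a set about which nothing is known but its measure.

\begin{lemma}\label{L4.3}
Let $L\ge1$ and $0<Q\le P$, and let $\calE\subseteq[-L,L]$ be measurable. Suppose that $\calE$ contains no triple $\alpha,\alpha+\beta_1,\alpha+\beta_2$ satisfying the hypotheses of Lemma~\ref{L4.2}. Then $\mes\calE\ll L/Q$.
\end{lemma}

\begin{proof}
Put $\ell=P^{-2}$ and $\calE_j=\calE\cap[j\ell,(j+1)\ell)$. It is enough to treat the even and the odd indices separately, so let $j_1<\ldots<j_m$ be those indices of one parity for which $\calE_j$ is non-empty. We have $\mes\calE_{j_1}\le\ell\le1/Q$, and we claim that
\begin{equation}\label{4.5}
\mes\calE_{j_i}\le12(j_i-j_{i-1})\ell/Q\qquad(2\le i\le m).
\end{equation}
Since $(j_m-j_1)\ell\ll L$, the lemma follows from this claim by summation.\par

Choose $\alpha\in\calE_{j_{i-1}}$, and put $d=j_i\ell-\alpha$ and $\calF=\calE_{j_i}-\alpha$. Then
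\[
\ell\le d\le(j_i-j_{i-1})\ell\quad\text{and}\quad\calF\subseteq[d,d+\ell].
\]
If $Q\ell\le4d$, then \eqref{4.5} is trivial. Otherwise, there are at least $Q\ell/(4d)$ integers $t$ with $Q(1-\ell/(2d))\le t\le Q$, and all of them are positive. The corresponding sets $t^{-1}\calF$ are pairwise disjoint. Indeed, a relation $\beta_1/t_1=\beta_2/t_2$ with $\beta_1,\beta_2\in\calF$ and $t_1<t_2$ would supply a triple of the excluded type. Furthermore, since $(1-\ell/(2d))^{-1}\le1+\ell/d$, all of these sets lie in the interval
\[
[d/Q,\ (d+\ell)(1+\ell/d)/Q],
\]
which has length at most $3\ell/Q$. By comparing measures, we deduce that
\[
\frac{Q\ell}{4d}\cdot\frac{\mes\calF}{Q}\le\frac{3\ell}{Q}.
\]
Thus $\mes\calF\le12d/Q$, and \eqref{4.5} follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T1.2}]
Let $\calE$ be the set whose measure is to be estimated. Take $K$ to be sufficiently large in terms of $C$, $w$ and $\kappa$, and define $U$ by the relation $s=KU^{-\kappa/8}$. We have to show that
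\begin{equation}\label{4.6}
\mes\calE\ll LU^{5/2}P^{-3}.
\end{equation}
Since $S(\alpha)\ll1$, the set $\calE$ is empty when $U<1$. When $1\le U\le P$, it follows from Lemma~\ref{L4.1} that any two points of $\calE$ at distance at most $U^{-3/2}$ are in fact at distance less than $UP^{-3}$. Each interval of length $U^{-3/2}$ therefore meets $\calE$ in a set of measure at most $UP^{-3}$, and this gives \eqref{4.6}.\par

Finally, suppose that $U>P$, and put $Q=P^2U^{-3/2}$. Then $Q\le P$ and $s^3=K^3(P^2/Q)^{-\kappa/4}$. Lemma~\ref{L4.2} shows that $\calE$ satisfies the hypothesis of Lemma~\ref{L4.3}, whence
\[
\mes\calE\ll L/Q=LU^{3/2}P^{-2}\le LU^{5/2}P^{-3}.
\]
This confirms \eqref{4.6} in the remaining case.
\end{proof}

\section{The Davenport--Heilbronn method}\label{S5}
Throughout this section we assume that $\nu\ge21$, and we take $\kappa=41/2$. We first attend to the singular integral. Put
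\[
J(\gamma)=\int_{\R^n}w(\bx)e(\gamma C(\bx))\d\bx.
\]
By comparing the sum \eqref{1.2} with this integral on cubes of side $1/P$, we see that
\begin{equation}\label{5.1}
S(\gamma P^{-3})=J(\gamma)+O((1+|\gamma|)/P).
\end{equation}

\begin{lemma}\label{L5.1}
The integral $\frJ_w=\int_\R J(\gamma)\d\gamma$ converges absolutely, and
\begin{equation}\label{5.2}
\frJ_w=\lim_{\eta\to0+}(2\eta)^{-1}\int_{|C(\bx)|<\eta}w(\bx)\d\bx>0.
\end{equation}
\end{lemma}

\begin{proof}
Fix $\gamma\ge1$, and apply Lemma~\ref{L4.1} with $\alpha=0$, $\beta=\gamma P^{-3}$ and $U=\gamma$. On letting $P\to\infty$ and recalling \eqref{5.1}, we obtain $J(0)J(\gamma)\ll\gamma^{-\kappa/4}$. Since $J(0)>0$ and $J(-\gamma)=\overline{J(\gamma)}$, the function $J$ is integrable. By Fourier inversion, the image of the measure $w(\bx)\d\bx$ under $C$ has a continuous density, whose value at $0$ is $\frJ_w$. This gives the equality in \eqref{5.2}.\par

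Next, choose a short vector $\bv$ with $C(\bv)>0$, so that $C(-\bv)<0$. For all sufficiently short vectors $\bx$ orthogonal to $\bv$, the function $t\mapsto C(\bx+t\bv)$ has a zero in $[-1,1]$. Its derivative is bounded there, so it is smaller than $\eta$ in absolute value on an interval of length $\gg\eta$. Since $w\gg1$ near the origin, the integral in \eqref{5.2} is $\gg\eta$, and hence $\frJ_w>0$.
\end{proof}

Let $\psi:\R\to\R$ be a continuous integrable function whose Fourier transform
\[
\widehat\psi(\alpha)=\int_\R\psi(t)e(-\alpha t)\d t
\]
vanishes outside an interval $[-\Lambda,\Lambda]$, where $\Lambda\ge1$. When $L\ge1$, we put
\[
R(P,L)=\sum_\bx w(\bx/P)\psi(LC(\bx)).
\]
We define the major arc $\frM$ and the minor arcs $\frm$ by
\[
\frM=\{\alpha:|\alpha|\le P^{-11/4}\}\quad\text{and}\quad\frm=\{\alpha:P^{-11/4}<|\alpha|\le\Lambda L\},
\]
and we write $s(P,L)=\sup_{\alpha\in\frm}|S(\alpha)|$.

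\begin{lemma}\label{L5.2}
Uniformly for $L\ge1$, one has
\[
R(P,L)=L^{-1}P^{n-3}\bigl(\widehat\psi(0)\frJ_w+o(1)+O(Ls(P,L)^{1/41})\bigr).
\]
\end{lemma}

\begin{proof}
By Fourier inversion,
\[
R(P,L)=L^{-1}P^n\int_{\frM\cup\frm}S(\alpha)\widehat\psi(\alpha/L)\d\alpha.
\]
Since $\widehat\psi$ is continuous, it follows from \eqref{5.1} and Lemma~\ref{L5.1} that the integral over $\frM$ is
\[
P^{-3}\int_{|\gamma|\le P^{1/4}}\bigl(J(\gamma)+O(P^{-3/4})\bigr)\bigl(\widehat\psi(0)+o(1)\bigr)\d\gamma=P^{-3}\bigl(\widehat\psi(0)\frJ_w+o(1)\bigr).
\]
Meanwhile, Theorem~\ref{T1.2} gives
\[
\int_\frm|S(\alpha)|\d\alpha\ll LP^{-3}\int_0^{s(P,L)}s^{-40/41}\d s\ll LP^{-3}s(P,L)^{1/41}.
\]
As $\widehat\psi$ is bounded, the lemma follows.
\end{proof}

In order to control $s(P,L)$, we use Weyl's inequality in the following form (see \cite[Lemma~4.4]{GT2012}). Suppose that $g$ is a real polynomial of degree at most $3$ with cubic coefficient $\theta$, that $0<\eta<1/2$, and that
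\[
\Bigl|\sum_{1\le t\le N}e(g(t))\Bigr|\ge\eta N.
\]
Then there is a natural number $q\ll\eta^{-O(1)}$ with $\|q\theta\|\ll\eta^{-O(1)}N^{-3}$, all implicit constants being absolute.

\begin{lemma}\label{L5.3}
There is a number $A\ge1$, depending only on $n$, with the following property. Suppose that $P$ is large, that $P^{-1/(5A)}\le s\le1/2$, and that $|S(\alpha)|\ge s$ for some $\alpha$ with $|\alpha|>P^{-11/4}$. Then there exist a natural number $q\ll s^{-A}$ and a non-zero integral cubic form $G$ such that every coefficient of $q\alpha C-G$ is $O(s^{-A}P^{-3})$. Moreover, one has $|q\alpha|\gg1$.
\end{lemma}

\begin{proof}
Let $\bv\in\Z^n$ satisfy $0<|\bv|\le3$. The support of the sum \eqref{1.2} meets $O(P^{n-1})$ cosets $\bx+\Z\bv$, and the sum over one of them must have absolute value $\gg sP$. By partial summation, there is a set of $N$ consecutive integers $t$, with $sP\ll N\ll P$, over which the sum of $e(\alpha C(\bx+t\bv))$ has absolute value $\gg sP$. The cubic coefficient of the phase is $\alpha C(\bv)$. Weyl's inequality therefore supplies a natural number $q_\bv\ll s^{-O(1)}$ with $\|q_\bv\alpha C(\bv)\|\ll s^{-O(1)}P^{-3}$.\par

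The coefficients of $6C$ are integral multiples of the numbers $T(\be_i,\be_j,\be_k)$, where $\be_1,\ldots,\be_n$ is the standard basis. These numbers are third differences of $C$ at the origin, and hence integral linear combinations of the values $C(\bv)$ with $|\bv|\le3$. We may thus take $q=6\prod_\bv q_\bv$, and obtain $G$ by rounding the coefficients of $q\alpha C$. If $G$ were zero, we should have $\alpha\ll s^{-A}P^{-3}\le P^{-14/5}$, contrary to our hypothesis. So $G\ne0$, and some coefficient of $q\alpha C$ has absolute value at least $1/2$. This proves the final assertion.
\end{proof}

\section{Conclusion of the proofs}\label{S6}
By Lemma~\ref{L5.3}, the minor arcs are harmless unless a multiple of $C$ is very close to an integral form. For irrational forms this cannot persist as $P\to\infty$. This is the observation underlying the variant of the Davenport--Heilbronn method due to Bentkus and G\"otze \cite{BG1999} and Freeman \cite{Fre2002}.

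\begin{proof}[Proof of Theorem~\ref{T1.3}]
We claim that $s(P,1)=o(1)$ for each fixed $w$ and $\psi$. If not, there is a fixed $s\in(0,1/2]$ such that, for arbitrarily large $P$, one has $|S(\alpha)|\ge s$ at some point $\alpha\in\frm$. The forms $G$ provided by Lemma~\ref{L5.3} then have bounded coefficients, so one of them occurs for arbitrarily large $P$. This non-zero integral form is a limit of real multiples of $C$, and is therefore itself such a multiple. Since $C$ is irrational, we have a contradiction, and the claim follows. Lemma~\ref{L5.2} now yields
\begin{equation}\label{6.1}
\sum_\bx w(\bx/P)\psi(C(\bx))=\bigl(\widehat\psi(0)\frJ_w+o(1)\bigr)P^{n-3}.
\end{equation}

Let $\eps>0$. The Beurling--Selberg construction (see \cite[Chapter~1]{Mon1994}) provides continuous integrable functions $\psi^\pm$, having compactly supported Fourier transforms, with
\[
\psi^-\le{\mathbf 1}_{(a,b)}\le\psi^+\quad\text{and}\quad\widehat{\psi^\pm}(0)=b-a\pm\eps.
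\]
Choose a smooth function $w^-:\R^n\to[0,1]$ that is supported in $[-1,1]^n$ and equal to $1$ for $|\bx|\le(1+\eps)^{-1}$, and put $w^+(\bx)=w^-(\bx/(1+\eps))$. It follows from \eqref{5.2} and the homogeneity of $C$ that $\frJ_{w^+}=(1+\eps)^{n-3}\frJ_{w^-}$. The upper and lower limits in \eqref{1.3} both lie between these two positive numbers. Since $\eps$ is arbitrary, the limit $\frJ$ exists and is positive, and $\frJ_{w^\pm}\to\frJ$ as $\eps\to0$. Finally, we have
\[
\sum_\bx w^-(\bx/P)\psi^-(C(\bx))\le\calN(P;a,b)\le\sum_\bx w^+(\bx/P)\psi^+(C(\bx)).
\]
The theorem follows on applying \eqref{6.1} to both sums, and then letting $\eps\to0$.
\end{proof}

For Theorem~\ref{T1.1}, we turn a good integral approximation to our advantage. Here we need a theorem of Browning, Dietmann and Elliott \cite{BDE2012}: there is an absolute constant $B\ge1$ such that every integral cubic form in at least $17$ variables, with coefficients bounded in absolute value by $H\ge1$, has an integral zero $\bx$ with $0<|\bx|\ll H^B$.

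\begin{proof}[Proof of Theorem~\ref{T1.1}]
By setting the surplus variables equal to zero, we may suppose that $n=31$. With $A$ and $B$ as above, put $\delta=1/(1000AB)$. If $\nu=0$ there is nothing to prove. If $1\le\nu\le20$, then Lemma~\ref{L2.2} provides an integral point $\bx$ with $0<|\bx|\le P$ and $C(\bx)\ll P^{-1/10}$, which suffices. We may therefore assume that $\nu\ge21$.\par

Choose the weight $w$ to be supported in $[-1,1]^n$. Let $\chi$ be a non-zero real Schwartz function with compactly supported Fourier transform, and put
\[
\psi(t)=(1-t^2)\chi(Kt)^2,
\]
where $K$ is so large that $\widehat\psi(0)>0$. Then $\widehat\psi$ has compact support, the function $\psi$ is bounded, and $\psi(t)\le0$ for $|t|\ge1$. We take $L=P^\delta$ and distinguish two cases.\par

Suppose first that $s(P,L)\le P^{-42\delta}$. Then $Ls(P,L)^{1/41}=o(1)$, and Lemma~\ref{L5.2} shows that $R(P,L)$ is positive and of order $P^{n-3-\delta}$. The point $\bx=\bzero$ contributes only $O(1)$ to $R(P,L)$, so some non-zero $\bx$ makes a positive contribution. Any such point satisfies $|\bx|\le P$ and $|C(\bx)|<P^{-\delta}$.\par

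Suppose next that $|S(\alpha)|>P^{-42\delta}$ for some $\alpha\in\frm$. We apply Lemma~\ref{L5.3} with $s=P^{-42\delta}$. Since $q\alpha\ll P^{42A\delta+\delta}$, the coefficients of the resulting form $G$ are $O(P^{43A\delta})$. Hence $G$ has an integral zero $\bx$ with
\[
0<|\bx|\ll P^{43AB\delta}\le P^{1/20}.
\]
On recalling that $|q\alpha|\gg1$, we conclude that
\[
C(\bx)\ll|q\alpha C(\bx)-G(\bx)|\ll P^{42A\delta-3}|\bx|^3\ll P^{-2}.
\]
When $P$ is large, this point again satisfies $0<|\bx|\le P$ and $|C(\bx)|<P^{-\delta}$, and the proof is complete.
\end{proof}

\end{document}
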